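\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{{\widehat{\rm vol}}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Val}{{\rm Val}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\tp}{{\bf top}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
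\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Finite Determinacy of the Metric Tangent Cones\\ and Interpolation on K-semistable Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two results on the two-step degeneration of klt singularities. The first says that for an $n$-dimensional klt singularity of volume density $\Theta$, both steps are determined by the jet of order $\lfloor (n+2)(\Theta^{-1}-1)\rfloor+1$. In particular this jet determines the metric tangent cone at a point of a Gromov-Hausdorff limit of K\"ahler-Einstein Fano manifolds. The linear growth in $\Theta^{-1}$ is optimal for klt singularities. The second is a sharp interpolation theorem, on which the first is based: on a K-semistable log Fano cone of density $\Theta$, arbitrary values at points of densities $\Theta_1,\dots,\Theta_\ell$ are attained by a function of degree at most $(\Theta_1+\cdots+\Theta_\ell)/\Theta-1$. It also gives the optimal constant in the Izumi inequality for the minimizing valuation, and the optimal bound $\mult\le \Theta^{1-n}$ for the multiplicity of a klt singularity.
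\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\bC$. Let $o$ be a point on a Gromov-Hausdorff (GH) limit $M_\infty$ of K\"ahler-Einstein Fano manifolds. Donaldson and Sun \cite{DS17} showed that the metric tangent cone $C$ at $o$ is reached from the germ $o\in M_\infty$ by two degenerations, through an intermediate cone $W$. They conjectured that $W$ and $C$ are invariants of the local ring $\cO_{M_\infty,o}$. This was proved for $W$ by Li and Xu \cite{LX18}, and for $C$ by Li, Wang and Xu \cite[Theorem 1.1]{LWX21}.

The theory has since grown in several directions. Every klt singularity is now known to have a canonical two-step degeneration \cite{Blu18,Xu20,XZ21,XZ25}. The cones that occur are bounded once the volume is bounded from below \cite{XZ24}. On the metric side, non-polarized limits and singular K\"ahler metrics are treated in \cite{DL26,GSS26}.

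Here we ask how much of the local ring is needed to find the tangent cone. We show that a finite jet is enough, also for non-isolated singularities, and that its order is bounded by an explicit linear function of the reciprocal of the volume density.

\subsection{Main results}

The \emph{$k$-jet} of a closed point $x\in X$ is the finite dimensional $\bC$-algebra $\cO_{X,x}/\fm_x^{k+1}$. For $n\ge 2$ and $0<\Theta\le 1$ we set
\begin{equation}\label{eq-k}
k(n,\Theta):=\left\lfloor (n+2)\Big(\frac1\Theta-1\Big)\right\rfloor+1 .
\end{equation}

\begin{thm}\label{t-metric}
Let $M_\infty$ and $M'_\infty$ be GH limits of $n$-dimensional K\"ahler-Einstein Fano manifolds, and let $o\in M_\infty$ be a point of volume density $\Theta$. If $o'\in M'_\infty$ has the same $k(n,\Theta)$-jet as $o$, then the metric tangent cones at $o$ and $o'$ are isomorphic as affine varieties with a Reeb vector field.
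\end{thm}

Nothing is assumed about the density at $o'$. Liu's inequality \cite{Liu18} gives $\Theta\ge (-K_{M_\infty})^n/(n+1)^n\ge (n+1)^{-n}$, so the jet of order $(n+2)(n+1)^n$ suffices at all points of all such limits.

For a klt singularity $x\in (X,\Delta)$ we define the \emph{density} by $\Theta:=\hvol(x,X,\Delta)/n^n$. On $M_\infty$ this is the metric volume density. We write $(W,\xi)$ for the K-semistable cone of a klt singularity and $(C,\xi)$ for its K-polystable degeneration (see Theorem \ref{t-sdt}). Theorem \ref{t-metric} is a special case of the following statement. The latter applies equally in any other setting where the metric tangent cone is known to be $C$.

\begin{thm}[Finite determinacy: klt singularities]\label{t-jets}
Let $x\in X$ and $x'\in X'$ be $n$-dimensional klt singularities, and let $\Theta$ be the density of $x\in X$. If their $k(n,\Theta)$-jets are isomorphic, then $(W,\xi)\cong(W',\xi')$ and $(C,\xi)\cong(C',\xi')$. In particular the two singularities have the same local volume.
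\end{thm}

That \emph{some} jet suffices can be deduced from the finite generation theorem of \cite{XZ25}, and \cite{XZ24} then gives an unspecified order depending on $n$ and a lower bound for $\Theta$. The content of Theorem \ref{t-jets} is the order \eqref{eq-k}. For each $n\ge3$, Example \ref{e-sharp} gives singularities of arbitrarily small density for which the order must be at least $2/\Theta-1$. So \eqref{eq-k} is optimal up to the factor $(n+2)/2$. We do not know whether this factor can be removed (see Remark \ref{r-open}).

The main ingredient is a statement about cones, and its constants are exact. We scale the Reeb vector of a K-semistable cone so that its log discrepancy is $n$. On a Ricci-flat K\"ahler cone, the degree of a homogeneous function is then its growth rate.

\begin{thm}[Interpolation: log Fano cones]\label{t-interp}
Let $(W,\Delta,\xi)$ be an $n$-dimensional K-semistable log Fano cone of density $\Theta$, with $A_{(W,\Delta)}(\wt_\xi)=n$. Let $p_1,\dots,p_\ell\in W$ be distinct closed points, and let $\Theta_i$ be the density of $p_i\in(W,\Delta)$. Then arbitrary values at $p_1,\dots,p_\ell$ are attained by a regular function on $W$ whose homogeneous components have degree at most
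\[
\frac{\Theta_1+\cdots+\Theta_\ell}{\Theta}-1 .
\]
\end{thm}

The cone may be irregular, and the vertex may be one of the points. The bound is attained for every $n$ and $\ell$ (Example \ref{e-veronese}). For $W=\bC^n$ it is the degree $\ell-1$ of Lagrange interpolation. For the vertex and one other point it says that the homogeneous functions of positive degree at most $1/\Theta$ have no common zero besides the vertex. When $W=\bC^n/G$ we have $1/\Theta=|G|$, so this extends Noether's bound \cite{Noe16}, up to integral closure, to all K-semistable cones.

Returning to general singularities, we obtain two further sharp inequalities. Write $\ord$ for the $\fm_x$-adic order, and put $\overline{\ord}(f)=\lim_j \ord(f^j)/j$.

\begin{thm}[Optimal Izumi and multiplicity bounds]\label{t-izumi}
Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity of density $\Theta$. Let $v$ be the minimizer of the normalized volume with $A_{(X,\Delta)}(v)=n$. Then
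\[
\overline{\ord}(f)\ \le\ v(f)\ \le\ \frac{1}{\Theta}\cdot\overline{\ord}(f)\quad\text{for all } f\in\cO_{X,x},
\qquad\text{and}\qquad \mult_xX\le \Theta^{1-n}.
\]
Both upper bounds are equalities for the quotient singularities $\frac1r(1,\dots,1)$.
\end{thm}

Izumi type inequalities on klt singularities go back to \cite{Li18}. A uniform inequality comparing log canonical thresholds with valuations is proved in \cite[Lemma 3.4]{Zhu24}. A non-explicit bound for the multiplicity in terms of the local volume is part of \cite[Theorem 1.3]{XZ24}. For related effective results involving the $F$-signature, see \cite{LP26,Fsig26}.

\medskip

We now describe the argument. To prove Theorem \ref{t-interp}, we put at each $p_i$ a graded sequence of ideals which is not klt and has the least possible multiplicity $n^n\Theta_i$. We then let the torus carry all the points into the vertex. The limiting sequence has multiplicity $n^n\sum\Theta_i$, and its multiplier ideals lie in the ideal of the limit of the points. If a homogeneous function $f$ of degree $d$ is not in that ideal, some valuation $w$ at the vertex detects this, and
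\[
\big(A(w)+w(f)\big)^n\cdot\vol(w)\ \le\ n^n\sum\Theta_i
\]
up to an arbitrarily small error. The key point (Proposition \ref{p-tangent}) is that K-semistability bounds the left-hand side from below by $n^n\Theta(1+d)$.

Passing to initial ideals in order to compare multiplicities with singularities is a method of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM04}, which was brought to normalized volumes in \cite{LX18,BL21}. Proposition \ref{p-tangent} refines the convexity of the volume along a segment of valuations used in \cite{LX18,XZ21,BLQ24}. The gain comes from applying convexity to $W$ cut by $f$, whose dimension is one less.

Interpolation at two points gives a presentation of the coordinate ring of $W$, as a module of rank one, in degrees at most $(n+2)(\Theta^{-1}-1)+1$. Any germ of the same dimension whose jet agrees up to that order inherits the presentation. We show that it then carries a valuation with the same graded ring.

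Section \ref{s-prelim} collects the results that we quote. Section \ref{s-cones} deals with cones: we prove the volume inequality in \ref{ss-volume} and Theorem \ref{t-interp} in \ref{ss-interp}, and we construct the presentation in \ref{ss-pres}. Section \ref{s-general} treats arbitrary klt singularities. We transfer the minimizer along an isomorphism of jets in \ref{ss-transfer}, finish the proofs in \ref{ss-completion}, and give examples in \ref{ss-examples}.

\bigskip

\noindent{\bf Notation and Conventions:} Our terminology for pairs is that of \cite{KM98}. Boundaries are effective $\bQ$-divisors, and the dimension $n$ is at least $2$. A singularity is the germ of a variety at a closed point. Isomorphisms of jets are isomorphisms of $\bC$-algebras.

\section{Preliminaries}\label{s-prelim}

\subsection{Normalized volumes and multiplier ideals}

Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity with local ring $(\cO,\fm)$, and let $\Val_{X,x}$ be the space of real valuations centered at $x$. For $v\in\Val_{X,x}$ put
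\[
\fa_\lambda(v)=\{f\in\cO\mid v(f)\ge\lambda\},\qquad
\vol(v)=\lim_{\lambda\to\infty}\frac{\dim_\bC \cO/\fa_\lambda(v)}{\lambda^n/n!}.
\]
The log discrepancy $A=A_{(X,\Delta)}$ is lower semicontinuous on $\Val_{X,x}$. Following \cite{Li18}, $\hvol(x,X,\Delta)$ is the infimum of $A(v)^n\vol(v)$ over the valuations with $A(v)<\infty$. We use the following facts.

\begin{enumerate}
\item[(V1)] The density $\Theta=\hvol(x,X,\Delta)/n^n$ satisfies $0<\Theta\le1$ (\cite{Li18}, \cite[Theorem 1.6]{LiuX19}).
\item[(V2)] If $A(v)<\infty$, then $v\le c\cdot\ord$ for some constant $c$ depending on $v$ and the singularity \cite{Li18}.
\item[(V3)] If $\fb_\bullet$ is a graded sequence of $\fm$-primary ideals, then
\[
\lim_{N\to\infty}\frac{\dim_\bC\cO/\fb_N}{N^n/n!}=\lim_{N\to\infty}\frac{\mult(\fb_N)}{N^n}
\]
(\cite[Theorem 3.8]{LM09}, \cite{Cut13}).
\item[(V4)] For an $\fm$-primary ideal $\fb$ and $w\in \Val_{X,x}$ we have $\mult(\fb)\ge w(\fb)^n\vol(w)$. Indeed $\fb^j\subset\fa_{jw(\fb)}(w)$ for all $j$.
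\end{enumerate}

For a nonzero ideal $\fc$ and $t>0$, let $\cJ(\fc^t)=\cJ(X,\Delta;\fc^t)$ be the multiplier ideal. A regular function $f$ lies in it if and only if
\begin{equation}\label{eq-mult}
A(E)+\ord_E(f)>t\cdot\ord_E(\fc)
\end{equation}
for all prime divisors $E$ on a fixed log resolution. If a valuation $u$ centered at $p$ satisfies $A(u)\le t\,u(\fc)$, then $\cJ(\fc^t)\subset\fm_p$. We also need the restriction theorem \cite[Theorem 9.5.13]{Laz04} for a product. It says that for an ideal $\mathfrak C$ on $X\times\bA^1$ whose restriction $\fc_0$ to $X\times\{0\}$ is nonzero,
\begin{equation}\label{eq-restr}
\cJ(X,\Delta;\fc_0^t)\subset \cJ(X\times\bA^1,\Delta\times\bA^1;\mathfrak C^t)\cdot\cO_{X\times\{0\}}.
\end{equation}

\subsection{K-semistable log Fano cones}

A \emph{log Fano cone} $(W,\Delta,\xi)$ consists of an affine klt pair $(W=\Spec R,\Delta)$, an effective action of a torus $T$ with weight decomposition $R=\bigoplus_\alpha R_\alpha$ and $R_0=\bC$, and a Reeb vector $\xi$. The last condition means that $\langle\alpha,\xi\rangle>0$ for all nonzero weights $\alpha$ of $R$. We denote the vertex by $o$.

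We always take $T$ to be the torus generated by $\xi$. A weight $\alpha$ is then determined by its \emph{degree} $\langle\alpha,\xi\rangle$, and we write $R=\bigoplus_{d\in\bR}R_d$. The degrees that occur form a discrete subset of $\bR_{\ge0}$. The valuation $\wt_\xi$ assigns to a function the lowest degree among its components.

For $r$ sufficiently divisible, $\cO_W(r(K_W+\Delta))$ has a homogeneous generator $\Omega$. For every Reeb vector $\zeta$, the $\zeta$-weight of $\Omega$ is $rA(\wt_\zeta)$. In particular $A(\zeta):=A(\wt_\zeta)$ is linear in $\zeta$ (see \cite[Section 2]{LX18}).

The cone is K-semistable if and only if $\wt_\xi$ minimizes the normalized volume at $o$ \cite{LX18}, and we use K-semistability only in this form. We call the cone \emph{normalized} if $A(\xi)=n$. A normalized K-semistable cone of density $\Theta$ has $\vol(\wt_\xi)=\Theta$.

\begin{thm}[\cite{Blu18,LX18,Xu20,XZ21,LWX21,XZ25}; see {\cite[Theorem 1.2]{XZ25}}]\label{t-sdt}
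Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity with local ring $\cO$.
\begin{enumerate}
\item[(1)] The normalized volume has a unique minimizer $v$ with $A(v)=n$. The ring $R=\gr_v\cO$ is finitely generated. With the degeneration $\Delta_W$ of $\Delta$ and the Reeb vector $\xi$ given by the grading, $(W=\Spec R,\Delta_W,\xi)$ is a normalized K-semistable log Fano cone of the same density.
\item[(2)] Conversely, a quasi-monomial valuation in $\Val_{X,x}$ with finitely generated graded ring is a minimizer if the degeneration that it induces is a K-semistable log Fano cone.
\item[(3)] A K-semistable log Fano cone has a special degeneration to a K-polystable one, which is unique up to isomorphism.
\end{enumerate}
\end{thm}

In (2), quasi-monomiality is automatic if the graded ring has Krull dimension $n$ (see \cite[Section 2.3]{LX18}).

A $T$-invariant valuation $w$ on $W$ satisfies $w(\sum_d g_d)=\min_d w(g_d)$. The following way of twisting it by $\xi$ is standard, and we recall the proof.

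\begin{lem}\label{l-twist}
Let $(W,\Delta,\xi)$ be a normalized log Fano cone, and let $w$ be a $T$-invariant divisorial valuation on $W$ with arbitrary center. For $s>0$ and $t\ge0$,
\[
w_{s,t}\Big(\sum_d g_d\Big):=\min_{g_d\ne0}\big(sd+t\,w(g_d)\big)
\]
is a valuation centered at $o$, and $A(w_{s,t})\le sn+tA(w)$.
\end{lem}

\begin{proof}
Let $\zeta$ be an integral Reeb vector, let $u$ be a positive rational multiple of $w$, and put $u_\zeta(\sum g_\alpha)=\min(\langle\alpha,\zeta\rangle+u(g_\alpha))$. Extend any valuation $\nu$ of $W$ to $\bA^1_z\times W$ by $\tilde\nu(\sum h_jz^j)=\min(j+\nu(h_j))$. The log discrepancy of $\tilde\nu$ for the boundary $\{z=0\}+\bA^1\times\Delta$ is $A(\nu)$.

Consider the automorphism $\sigma(z,p)=(z,\zeta(z)\cdot p)$ of $\bC^*\times W$. We have $\sigma^*(g_\alpha z^j)=g_\alpha z^{j+\langle\alpha,\zeta\rangle}$. As $u$ is invariant, $u_\zeta$ is therefore a valuation and $\sigma_*\tilde u=\widetilde{u_\zeta}$. Moreover $\sigma^*$ multiplies the generator $(dz/z)^{r}\otimes\Omega$ by $z^{rA(\zeta)}$. Hence $A(u_\zeta)=A(u)+A(\zeta)$. By rescaling, this holds for rational $\zeta$ too.

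Finally $w_{s,t}$ is a pointwise limit of such valuations, with $\zeta\to s\xi$ and $u\to tw$. We conclude by the lower semicontinuity of $A$.
\end{proof}

\section{Case of log Fano cones}\label{s-cones}

In this section $(W=\Spec R,\Delta,\xi)$ is a normalized K-semistable log Fano cone of dimension $n$ and density $\Theta$.

\subsection{A volume inequality for homogeneous functions}\label{ss-volume}

Part (1) below is known: it contains the Lichnerowicz bound of \cite{GMSY07}. Part (2) is the main technical result of the paper.

\begin{prop}\label{p-tangent}
Let $0\ne f\in R_d$ with $d>0$, and let $w$ be a $T$-invariant divisorial valuation on $W$.
\begin{enumerate}
\item[(1)] We have $w(f)\le d\cdot A(w)$. Moreover $d\ge1$.
\item[(2)] If $w$ is centered at $o$, then
\begin{equation}\label{eq-tangent}
\big(A(w)+w(f)\big)^n\cdot\vol(w)\ \ge\ n^n\,\Theta\,(1+d).
\end{equation}
\end{enumerate}
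\end{prop}

Note that \eqref{eq-tangent} also holds for $d=0$, where it is just K-semistability.

\begin{proof}
Put $a=A(w)$ and $b=w(f)$. Let $U$ be the convex cone $\{s>0,\ t\ge0\}$. If $w$ is centered at $o$, we add to $U$ the ray $\{s=0,\ t>0\}$, on which we set $w_{0,t}=tw$.

\medskip\noindent\emph{Step 1: a log-convex function.}
The valuation $w$ filters each finite dimensional space $R_m$. Let $S$ be the multiset of all pairs $(m,\lambda)$, where $\lambda$ runs over the jumping numbers of $R_m$ with multiplicity. Define $S'$ in the same way for $R/fR$ with the quotient filtration. Since $w(fg)=b+w(g)$, the pairs of the subspace $fR$ are those of $R$ translated by $(d,b)$. So
\[
S=\big(S+(d,b)\big)\sqcup S'.
\]
For $(s,t)\in U$ put $H(s,t)=\sum_{(m,\lambda)\in S}e^{-sm-t\lambda}$, and define $H'(s,t)$ by the same sum over $S'$. Then $H'=(1-e^{-sd-tb})H$.

The number of pairs in $S$ with $sm+t\lambda<y$ is $\dim R/\fa_y(w_{s,t})$, which is asymptotic to $\vol(w_{s,t})\,y^n/n!$. Hence the sums converge, and $\epsilon^nH(\epsilon s,\epsilon t)\to\vol(w_{s,t})$ as $\epsilon\to0^+$. It follows that
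\[
\psi(s,t):=(sd+tb)\cdot\vol(w_{s,t})=\lim_{\epsilon\to0^+}\epsilon^{n-1}H'(\epsilon s,\epsilon t).
\]
The function $H'$ is non-increasing in $t$, and it is log-convex by H\"older's inequality. Both properties pass to $\psi$. Also $\psi$ is positive and homogeneous of degree $1-n$, and $\psi(1,0)=d\Theta$.

Set $\chi=\big(\psi/(d\Theta)\big)^{-1/(n-1)}$. It is homogeneous of degree one and non-decreasing in $t$, with $\chi(1,0)=1$. We claim that
\beg{equation}\label{eq-super}
\chi(P+Q)\ge\chi(P)+\chi(Q)\qquad\text{for } P,Q\in U.
\end{equation}
Indeed, the point $(P+Q)/(\chi(P)+\chi(Q))$ is a convex combination of $P/\chi(P)$ and $Q/\chi(Q)$. At these two points $\psi=d\Theta$. By log-convexity $\psi\le d\Theta$, that is $\chi\ge1$, at the convex combination.

\medskip\noindent\emph{Step 2: using K-semistability.}
By Lemma \ref{l-twist} we have $(n+ta)^n\vol(w_{1,t})\ge n^n\Theta$. In terms of $\chi$ this reads
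\begin{equation}\label{eq-chi}
\chi(1,t)^{n-1}\le\frac{(1+ta/n)^n}{1+tb/d}=1+t\Big(a-\frac bd\Big)+O(t^2).
\end{equation}
Since $\chi(1,t)\ge1$, we get $b\le da$. Apply this to $w=\ord_F$, where $F$ is a component of ${\rm div}(f)$. Then $a\le1\le b$, so $d\ge1$. This proves (1).

Now let $w$ be centered at $o$, so that $b>0$. Put $c=\chi(0,1)$. Then
\[
c^{\,n-1}=\frac{d\,\Theta}{b\cdot\vol(w)}.
\]
By \eqref{eq-super} we have $\chi(1,t)\ge1+tc$, and \eqref{eq-chi} gives $(n-1)c\le a-b/d$. The inequality of arithmetic and geometric means now yields
\[
a+b\ \ge\ (n-1)c+\frac{b(1+d)}{d}\ \ge\ n\left(c^{\,n-1}\cdot\frac{b(1+d)}{d}\right)^{1/n}
= n\left(\frac{\Theta(1+d)}{\vol(w)}\right)^{1/n}.
\]
This is \eqref{eq-tangent}.
\end{proof}

\subsection{Proof of the interpolation theorem}\label{ss-interp}

For $0\ne g\in R$, let $\tp(g)$ be its homogeneous component of \emph{highest} degree. For an ideal $\fc$, let $\tp(\fc)$ be the homogeneous ideal spanned by the $\tp(g)$ with $0\neq g\in\fc$. The increasing filtration $R_{\le d}$ induces a filtration on $R/\fc$ whose graded ring is $R/\tp(\fc)$. In particular $\fc$ and $\tp(\fc)$ have the same colength. Since $R$ is a domain, $\tp(\fc)\tp(\fc')\subset\tp(\fc\fc')$.

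\begin{lem}\label{l-top}
Let $\fc$ and $I$ be ideals of finite colength in $R$, and let $t>0$. If $\cJ(\fc^t)\subset I$, then $\cJ(\tp(\fc)^t)\subset\tp(I)$.
\end{lem}

\begin{proof}
Choose finitely many elements of $\fc$ whose top components generate $\tp(\fc)$, and do the same for $I$. Let $\zeta$ be an integral Reeb vector whose direction is so close to that of $\xi$ that these elements have the same top components for $\zeta$ as for $\xi$. The top ideals for $\zeta$ then contain those for $\xi$ and have the same colengths. So they are equal.

On $W\times\bC^*$, consider the subschemes whose fibers over $z$ are $\zeta(z)\cdot V(\fc)$ and $\zeta(z)\cdot V(I)$. Let $\mathfrak C,\mathfrak I\subset R[z]$ be the ideals of their scheme-theoretic closures in $W\times\bA^1$. These ideals restrict to $\tp(\fc)$ and $\tp(I)$ at $z=0$. The action of $\zeta$ defines an automorphism of the pair $(W,\Delta)\times\bC^*$, so the hypothesis gives $\cJ(\mathfrak C^t)\subset\mathfrak I$ over $\bC^*$. As $\mathfrak I$ is saturated with respect to $z$, the inclusion holds on all of $W\times\bA^1$. Now apply \eqref{eq-restr}.
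\end{proof}

\begin{proof}[Proof of Theorem \ref{t-interp}]
Let $I$ be the ideal of the reduced set $\{p_1,\dots,p_\ell\}$. The map $R_{\le d}\to R/I=\bC^\ell$ is surjective if and only if $R/\tp(I)$ vanishes in all degrees greater than $d$. So let $f\in R_d$ be an element which is not in $\tp(I)$. We have to prove that
\begin{equation}\label{eq-goal}
\Theta(1+d)\le\Theta_1+\cdots+\Theta_\ell .
\end{equation}

Let $u_i$ be the minimizer of the normalized volume at $p_i\in(W,\Delta)$, scaled so that $A(u_i)=1$. Then $\vol(u_i)=n^n\Theta_i$. For $N\ge1$ define
\[
\fc_N=\{g\in R\mid u_i(g)\ge N\text{ for all }i\},\qquad \fb_N=\tp(\fc_N).
\]
The $\fb_N$ are proper homogeneous ideals of finite colength, so they are $\fm_o$-primary. They form a graded sequence. By the Chinese remainder theorem,
\[
\dim R/\fb_N=\dim R/\fc_N=\sum_i\dim\cO_{W,p_i}/\fa_N(u_i).
\]
Hence (V3) gives
\begin{equation}\label{eq-limit}
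\lim_{N\to\infty}\frac{\mult(\fb_N)}{N^n}=n^n(\Theta_1+\cdots+\Theta_\ell).
\end{equation}

Since $A(u_i)\le u_i(\fc_N)/N$ for every $i$, we have $\cJ(\fc_N^{1/N})\subset I$. By Lemma \ref{l-top}, $f\notin\cJ(\fb_N^{1/N})$. Apply \eqref{eq-mult} on a $T$-equivariant log resolution of $(W,\Delta)$ and $\fb_N$. We find a prime divisor $E$ on it such that $w=\ord_E$ satisfies
\[
A(w)+w(f)\le w(\fb_N)/N .
\]
In particular $w(\fb_N)>0$. So $E$ is a component of the invariant divisor defined by $\fb_N$, and $w$ is $T$-invariant and centered at $o$. By (V4) and Proposition \ref{p-tangent},
\[
\frac{\mult(\fb_N)}{N^n}\ \ge\ \big(A(w)+w(f)\big)^n\vol(w)\ \ge\ n^n\Theta(1+d).
\]
Letting $N\to\infty$ and using \eqref{eq-limit}, we obtain \eqref{eq-goal}.
\end{proof}

\begin{cor}\label{c-noether}
\begin{enumerate}
\item[(1)] The homogeneous functions with degree in $(0,1/\Theta]$ have no common zero on $W\setminus\{o\}$.
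\item[(2)] The homogeneous functions of degree at most $2/\Theta-1$ separate the points of $W$.
\end{enumerate}
\end{cor}

\begin{proof}
All densities are at most $1$ by (V1). For (1), apply Theorem \ref{t-interp} to $o$ and a point $p\ne o$. We get $g\in R_{\le1/\Theta}$ with $g(o)=0$ and $g(p)=1$, and some component of $g$ of positive degree is nonzero at $p$. For (2), apply the theorem to two arbitrary points.
\end{proof}

\subsection{Presentations in bounded degree}\label{ss-pres}

For the comparison of jets it is more economical to present $R$ as a module than as an algebra.

\begin{defn}\label{d-pres}
A \emph{presentation of height at most $\kappa$} of $R$ consists of the following data.
\begin{enumerate}
\item[(1)] A polynomial ring $P$ on finitely many variables of positive real degrees, and a graded homomorphism $P\to R$ such that $W\to\Spec P$ is finite and birational onto its image.
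\item[(2)] Homogeneous generators $b_1=1,b_2,\dots,b_q$ of the $P$-module $R$, of degree at most $\kappa-1$, whose module of relations is generated in degrees at most $\kappa$.
\end{enumerate}
\end{defn}

\begin{prop}\label{p-pres}
Put $D=1/\Theta$.
\begin{enumerate}
\item[(1)] Let $P_0$ be the polynomial ring on a homogeneous basis of $\bigoplus_{0<d\le D}R_d$. Then $R$ is a finite $P_0$-module, and $\Tor_j^{P_0}(R,\bC)$ vanishes in degrees greater than $n(D-1)+jD$.
\item[(2)] $R$ has a presentation of height at most $(n+2)(D-1)+1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Finiteness follows from Corollary \ref{c-noether}(1). The bound on $\Tor$ is then a regularity estimate of the kind used in invariant theory (compare \cite{Der04}).

Since $(W,\Delta)$ is klt, $R$ is Cohen-Macaulay. If $\sigma\ne0$ is a homogeneous section of $\omega_W$, then $\sigma^{r}$ is a section of $\cO_W(r(K_W+\Delta))=R\cdot\Omega$, and $\deg\Omega=rn$. So $\deg\sigma\ge n$. By graded local duality, $H^n_{\fm_o}(R)$ is concentrated in degrees at most $-n$.

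Let $K_\bullet$ be the Koszul complex on the variables of $P_0$. The homology of $K_\bullet\otimes R$ has finite length. So this complex is quasi-isomorphic to $K_\bullet\otimes R\Gamma_{\fm_o}(R)$, and
\[
\Tor_j^{P_0}(R,\bC)=H_j(K_\bullet\otimes R)\cong H_{n+j}\big(K_\bullet\otimes H^n_{\fm_o}(R)\big).
\]
The free module $K_{n+j}$ has a basis in degrees at most $(n+j)D$. Therefore the right-hand side lies in degrees at most $(n+j)D-n$.

(2) Put $\kappa=(n+2)(D-1)+1$, and recall that $D\ge1$. Let $P$ be obtained from $P_0$ by adding variables $z_i$ for a homogeneous basis of $\bigoplus_{D<d\le2D-1}R_d$. By Corollary \ref{c-noether}(2), the finite morphism $W\to\Spec P$ is injective. As we are in characteristic zero, it is birational onto its image.

Let $b_1=1,\dots,b_q$ be minimal homogeneous generators of $R$ over $P_0$. By (1) their degrees are at most $n(D-1)\le\kappa-1$. Their relations over $P_0$ are generated in degrees at most $(n+1)(D-1)+1\le\kappa$. For all $i$ and $j$, choose a homogeneous relation
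\[
z_ib_j=\sum_l p_{ijl}\,b_l,\qquad p_{ijl}\in P_0 .
\]
Its degree is at most $2D-1+n(D-1)=\kappa$. Modulo these, any relation over $P$ reduces to a relation over $P_0$. So the relations over $P$ are generated in degrees at most $\kappa$.
\end{proof}

In particular $R$ is generated as an algebra in degrees at most $n(\Theta^{-1}-1)+1$.

\section{General case of klt singularities}\label{s-general}

Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity of density $\Theta$, with local ring $(\cO,\fm)$. Let $v$ and $R=\gr_v\cO$ be as in Theorem \ref{t-sdt}(1). Write $\widehat\cO$ for the completion and $\fa_\lambda=\fa_\lambda(v)\widehat\cO$, so that $\fa_\lambda=\widehat\cO$ for $\lambda\le0$. We keep the letter $\fm$ for the maximal ideal of $\widehat\cO$. By Proposition \ref{p-tangent}(1), all positive degrees of $R$ are at least $1$. Hence
\begin{equation}\label{eq-lich}
\fm\cdot\fa_\lambda\subset\fa_{\lambda+1}\qquad\text{and}\qquad\fm^j\subset\fa_j .
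\end{equation}

\subsection{Transferring the minimizer along a jet}\label{ss-transfer}

Let $P=\bC[y_1,\dots,y_m]\to R$ be a graded homomorphism with $\deg y_i=d_i>0$. Let $b_1=1,\dots,b_q$ be homogeneous generators of $R$ as a $P$-module. Lift the images of the $y_i$ to $\fa_{d_i}(v)$, and lift $b_j$ to $\fa_{\deg b_j}(v)$. We use the same letters for the lifts, and we lift $b_1$ to $1$.

Put $\widehat P=\bC[[y_1,\dots,y_m]]$ and $\Lambda=\bigoplus_j\widehat P\,e_j$, with $\deg e_j=\deg b_j$. Let $\Lambda^\lambda\subset\Lambda$ consist of the series all of whose monomials have degree at least $\lambda$. The lifts define a $\widehat P$-linear map
\[
\pi\colon\Lambda\to\widehat\cO,\qquad e_j\mapsto b_j .
\]

\begin{lem}\label{l-lift}
We have $\pi(\Lambda^\lambda)=\fa_\lambda$ for all $\lambda$. Every nonzero homogeneous relation $\rho\in\bigoplus_jPe_j$ among the $b_j\in R$ is the lowest degree part of an element $\tilde\rho\in\ker\pi$.
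\end{lem}

\begin{proof}
Clearly $\pi(\Lambda^\lambda)\subset\fa_\lambda$, and $\pi$ is surjective on graded pieces. The degrees are discrete, so any $g\in\fa_\lambda$ can be approximated to arbitrarily high degree by the partial sums of a series $\tau\in\Lambda^\lambda$. Then $g-\pi(\tau)\in\bigcap_\mu\fa_\mu$, and this intersection is zero by (V2). For the second statement, $\pi(\rho)$ lies in $\fa_\mu$ for some $\mu>\deg\rho$. Subtract from $\rho$ a preimage of $\pi(\rho)$ in $\Lambda^\mu$.
\end{proof}

\begin{prop}\label{p-transfer}
Assume that $R$ has a presentation of height at most $\kappa$. Let $(\cO',\fm')$ be the local ring of a closed point $x'$ on an $n$-dimensional variety $X'$. Assume that there is an isomorphism $\phi\colon\cO/\fm^N\to\cO'/\fm'^N$ for some integer $N>\kappa$. Then there is a valuation $v'\in\Val_{X',x'}$ such that $\gr_{v'}\cO'\cong R$ as $\bR$-graded algebras.
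\end{prop}

\begin{proof}
We apply the construction above to the given presentation. Let $\fn$ be the maximal ideal of $\widehat{\cO}'$. Choose lifts $y_i'\in\fm'$ of $\phi(y_i)$ and $b_j'\in\cO'$ of $\phi(b_j)$, with $b_1'=1$. They make $\widehat{\cO}'$ a $\widehat P$-algebra and define
\[
\pi'\colon\Lambda\to\widehat{\cO}',\qquad e_j\mapsto b_j'.
\]
Modulo $\fn^N$ we have $\pi'=\phi\circ\pi$. Put $F^\lambda=\pi'(\Lambda^\lambda)$. For the moment this is only a filtration by $\widehat P$-submodules. With $d_{\max}=\max_i d_i$, it satisfies
\begin{equation}\label{eq-sep}
F^\lambda\subset\fn^{j}\qquad\text{whenever } j\le(\lambda-\kappa)/d_{\max}.
\end{equation}

\medskip\noindent\emph{Step 1: we have $\fn^N\subset F^N$, and $\pi'$ is surjective.}
For $\lambda\le N$, the ideal $\fa_\lambda$ contains $\fm^N$ by \eqref{eq-lich}. Let $G^\lambda\supset\fn^N$ be the ideal of $\widehat{\cO}'$ which corresponds to it under $\phi$. By Lemma \ref{l-lift} and \eqref{eq-lich},
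\[
G^\lambda=F^\lambda+\fn^N\quad(\lambda\le N),\qquad \fn\, G^\lambda\subset G^{\lambda+1}\quad(\lambda\le N-1).
\]
Since $N-1>\kappa-1\ge\deg e_j$, every monomial of $\Lambda^{N-1}$ is divisible by some $y_i$. Thus $\fa_{N-1}=\sum_iy_i\,\fa_{N-1-d_i}$, and therefore
\[
\fn^{N-1}\subset G^{N-1}\subset\sum_iy_i'\,G^{N-1-d_i}+\fn^N .
\]
Multiplying by $\fn$ gives $\fn^N\subset\sum_iy_i'G^{N-d_i}+\fn^{N+1}$. By Nakayama's lemma over $\widehat{\cO}'$, we can drop the last term. So
\begin{equation}\label{eq-nak}
\fn^N\subset\sum_iy_i'\,G^{N-d_i}\subset F^N+\sum_iy_i'\,\fn^N .
\end{equation}
The first inclusion shows that the $y_i'$ generate an $\fn$-primary ideal. Hence $\widehat{\cO}'$ is a finite $\widehat P$-module. Nakayama's lemma over $\widehat P$, applied to $(\fn^N+F^N)/F^N$, now turns \eqref{eq-nak} into $\fn^N\subset F^N$. It follows that $F^\lambda=G^\lambda$ for all $\lambda\le N$. In particular $F^0=\widehat{\cO}'$, and $F^\lambda=\fn$ for $0<\lambda\le 1$.

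\medskip\noindent\emph{Step 2: we have $\gr_F\widehat{\cO}'\cong R$ as graded $P$-modules.}
The map $\pi'$ induces a surjection $\bigoplus_jPe_j\to\gr_F\widehat{\cO}'$. Let $\rho$ be a homogeneous relation of $R$ of degree at most $\kappa$, and let $\tilde\rho\in\ker\pi$ be as in Lemma \ref{l-lift}. Then $\pi'(\tilde\rho)\in\fn^N\subset F^N$. Since $N>\deg\rho$, the image of $\rho$ in $\gr_F\widehat{\cO}'$ is zero. Such relations generate all relations, so we obtain a surjection of graded $P$-modules
\[
\theta\colon R\to\gr_F\widehat{\cO}',\qquad 1\mapsto[1].
\]

Let $\overline P$ be the image of $P$ in $R$. By Definition \ref{d-pres}(1), $R$ is a finite torsion free $\overline P$-module of rank one. If $\ker\theta\ne0$, then $R/\ker\theta$ is annihilated by a nonzero homogeneous element $h\in\overline P$. In that case
\[
\dim\widehat{\cO}'/F^\lambda\le\dim(R/hR)_{<\lambda}=\dim R_{<\lambda}-\dim R_{<\lambda-\deg h}=o(\lambda^n).
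\]
This contradicts \eqref{eq-sep}, because $\dim\cO'=n$. So $\theta$ is an isomorphism, and we use it to identify the two modules.

\medskip\noindent\emph{Step 3: the filtration comes from a valuation.}
By \eqref{eq-sep} the filtration is separated. So for $0\ne g\in\widehat{\cO}'$ we can define $v'(g)=\max\{\lambda\mid g\in F^\lambda\}$, together with a nonzero initial form $[g]\in R_{v'(g)}$. We put $v'(0)=\infty$. For $g\neq0$ let
\[
\mu=\min_j\big(v'(gb_j')-\deg b_j\big).
\]
This is finite, because $b_1'=1$. Multiplication by $g$ is $\widehat P$-linear, so $gF^\lambda\subset F^{\lambda+\mu}$ for all $\lambda$. Hence it induces a $P$-linear map $\gamma\colon R\to R$ of degree $\mu$, which is nonzero by the choice of $\mu$.

Since $R$ is a domain with the same fraction field as $\overline P$, the map $\gamma$ is multiplication by $\gamma(1)$. So $\gamma(1)\ne0$, which means that $v'(g)=\mu$ and $[g]=\gamma(1)$. For any $g'\ne0$ we then have $\gamma([g'])=[g][g']\ne0$. Therefore
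\[
v'(gg')=v'(g)+v'(g')\qquad\text{and}\qquad[gg']=[g][g'] .
\]
Thus $v'$ is a valuation and $\gr_{v'}\widehat{\cO}'\cong R$ as graded algebras. By Step 1, $v'\ge1$ on $\fn$. So $v'$ is centered at $x'$, each $F^\lambda$ contains a power of $\fn$, and the restriction of $v'$ to $\cO'$ has the same graded ring.
\end{proof}

\subsection{Completion of the proofs of the main theorems}\label{ss-completion}

\begin{proof}[Proof of Theorem \ref{t-jets}]
Put $\kappa=(n+2)(\Theta^{-1}-1)+1$ and $N=k(n,\Theta)+1$, so that $N>\kappa$. By Propositions \ref{p-pres} and \ref{p-transfer}, there is $v'\in\Val_{X',x'}$ with $\gr_{v'}\cO_{X',x'}\cong R$ as $\bR$-graded algebras. This ring is finitely generated of dimension $n$, so $v'$ is quasi-monomial. The grading determines the torus and the Reeb vector. Hence the degeneration of $X'$ induced by $v'$ is the K-semistable Fano cone $(W,\xi)$.

By Theorem \ref{t-sdt}(2), $v'$ minimizes the normalized volume of the klt singularity $x'\in X'$. By the uniqueness in Theorem \ref{t-sdt}(1), we get $(W',\xi')\cong(W,\xi)$, and the local volumes agree. Theorem \ref{t-sdt}(3), which is \cite[Theorem 1.2]{LWX21}, then gives $(C',\xi')\cong(C,\xi)$.
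\end{proof}

\begin{proof}[Proof of Theorem \ref{t-metric}]
The limits $M_\infty$ and $M'_\infty$ are klt projective varieties \cite{DS14}. The volume density at $o$ equals $\hvol(o,M_\infty)/n^n$ (see \cite[Appendix C]{HS17} and \cite[Section 5]{LX18}). By \cite[Theorem 1.4]{LX18} and \cite[Section 4.3]{LWX21}, the metric tangent cone at any point of such a limit, with its Reeb vector field, is the K-polystable degeneration of the K-semistable cone of that point. So Theorem \ref{t-jets} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-izumi}]
Put $D=1/\Theta$ and $c=n(D-1)$. By \eqref{eq-lich} we have $\ord(f)\le v(f)$. Now apply Lemma \ref{l-lift} to the ring $P_0$ of Proposition \ref{p-pres}(1) and to minimal generators of $R$ over it. The variables have degree at most $D$, and the generators have degree at most $c$. So a monomial of $\Lambda^\lambda$ has at least $(\lambda-c)/D$ factors $y_i$. Hence
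\begin{equation}\label{eq-izumi}
\ord(f)\le v(f)\le D\cdot\ord(f)+c\qquad\text{for all } f\in\cO .
\end{equation}
Apply this to $f^j$, divide by $j$, and let $j\to\infty$. This gives the first assertion.

By \eqref{eq-izumi} we also have $\fa_{Dj+c}(v)\subset\fm^j$ for all $j$. Comparing colengths gives
\[
\mult_xX\le D^n\vol(v)=\Theta^{1-n}.
\]
The equality statement is checked in Example \ref{e-veronese}.
\end{proof}

\subsection{Examples}\label{ss-examples}

For a finite group $G\subset{\rm GL}_n(\bC)$ without reflections, $\bC^n/G$ is a flat cone. With the usual degree of polynomials it is a normalized K-polystable Fano cone of density $1/|G|$.

\begin{exmp}\label{e-veronese}
Let $W=\frac1r(1,\dots,1)$, so that $\Theta=1/r$. Then $v=r\cdot\ord$ and $\mult_oW=r^{n-1}$. So both upper bounds in Theorem \ref{t-izumi} are attained.

Next take the vertex and $\ell-1$ further points on the image of a line through $0\in\bC^n$. This image is an affine line whose coordinate has degree $r$, so interpolation at the $\ell$ points requires degree $(\ell-1)r$. The bound in Theorem \ref{t-interp} is $r(\frac1r+\ell-1)-1=(\ell-1)r$.
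\end{exmp}

\begin{exmp}\label{e-sharp}
Let $n\ge3$ and $r\ge2$. In $\bC^{n+1}$ consider
\[
X=\{z_1z_2+z_3^r=0\},\qquad X'=\{z_1z_2+z_3^r+z_4^{2r-1}=0\}.
\]
They have the same $(2r-2)$-jet at the origin. The first is the flat cone $(\bC^2/\mu_r)\times\bC^{n-2}$, of density $\Theta=1/r$.

By Collins and Sz\'ekelyhidi \cite{CS19}, the threefold $\{z_1z_2+z_3^p+z_4^q=0\}$ has a Ricci-flat K\"ahler cone metric when $p<2q$ and $q<2p$. Hence so does $X'$, which is the product of such a threefold with $\bC^{n-3}$. By \cite[Appendix A]{LWX21}, both $X$ and $X'$ are K-polystable, so each is its own cone $C$. They are not isomorphic, since their singular loci have dimensions $n-2$ and $n-3$. Thus the order in Theorem \ref{t-jets} cannot be less than $2/\Theta-1$.

For $n=2$, the singularities $A_{r-1}$ and $A_r$ show in the same way that it cannot be less than $1/\Theta$.
\end{exmp}

\begin{rem}\label{r-open}
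Suppose that the K-semistable cone of $x\in X$ is a quotient $\bC^n/G$ as above. The relations among minimal generators of its coordinate ring are generated in degrees at most $2|G|$, by a theorem of Derksen \cite{Der04}. So $R$ has a presentation of height at most $2/\Theta$, with $q=1$. By Proposition \ref{p-transfer}, Theorem \ref{t-jets} then holds with the order $2/\Theta$, which is within $1$ of the lower bound in Example \ref{e-sharp}.

It is natural to ask whether the order $\lfloor2/\Theta\rfloor$ is enough for every klt singularity. We have not proved this. In our argument the dimension enters the order only through the Koszul estimate in Proposition \ref{p-pres}(1).
\end{rem}

\end{document}
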